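\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HD}{\mathcal{H}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\uu}{\mathbf{u}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Elliptic measure and rectifiability in higher co-dimension]{Elliptic measure does not detect rectifiability in higher co-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
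In co-dimension one, absolute continuity of harmonic measure forces the boundary to be rectifiable. For boundaries of dimension $d<n-1$, the Laplacian is replaced by the degenerate operators $L_\beta$ of David, Feneuil and Mayboroda, whose elliptic measure is $A_\infty$ on uniformly rectifiable sets. The converse was expected to hold for all but one value of $\beta$. We show that it fails for every $n$, $d$ and $\beta$: there are purely unrectifiable Ahlfors regular sets on which elliptic measure with pole at infinity is exactly Hausdorff measure. The same happens for every operator of this type that depends continuously on the boundary and commutes with similarities. Our main tool is a Borsuk--Ulam theorem on the binary tree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How much of the geometry of a boundary can be recovered from the harmonic functions that vanish on it? This question goes back to F.~and M.~Riesz and to Dahlberg \cite{Dah77}, and in co-dimension one it now has a precise answer. If $\omega$ is the harmonic measure of a domain $\Omega\subset\R^n$, then:
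\begin{enumerate}[(i)]
\item when $\Omega$ is uniform and $\partial\Omega$ is Ahlfors regular, $\omega\in A_\infty(\HD^{n-1}|_{\partial\Omega})$ if and only if $\partial\Omega$ is uniformly rectifiable \cite{HM14,HMU14};
\item for any $\Omega$, if $\omega\ll\HD^{n-1}$ on a set $F$ of finite $\HD^{n-1}$ measure, then $\omega|_F$ is rectifiable \cite{AHM16}.
\end{enumerate}

David, Feneuil and Mayboroda \cite{DFM21,DFM19} began a program to extend this picture to domains $\Omega=\R^n\setminus\Gamma$, where $\Gamma$ is Ahlfors regular of dimension $d<n-1$. Given a $d$-Ahlfors regular measure $\mu$ with support $\Gamma$, such as $\sigma=\HD^d|_\Gamma$, and $0<\beta<\infty$, they consider
\begin{equation}\label{eq:L}
L_\beta=-\divv\big(D_\beta^{-n+d+1}\nabla\,\cdot\,\big),\qquad
D_\beta(X)=\Big(\int |X-y|^{-d-\beta}\,d\mu(y)\Big)^{-1/\beta}.
\end{equation}
We also allow $\beta=\infty$, with $D_\infty=\delta\coloneqq\dist(\cdot,\Gamma)$. In many respects these operators behave like the Laplacian. For finite $\beta$, their elliptic measure is $A_\infty(\sigma)$ on Lipschitz graphs with small constant \cite{DFM19}, and in fact on all uniformly rectifiable sets \cite{DM23,Fen22}. Near $C^{1,1}$ graphs, Engelstein, Jeznach and Sire \cite{EJS25} proved boundary unique continuation and singular set estimates.

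What has been missing is the converse, that good boundary behavior of solutions requires some regularity of $\Gamma$. David, Engelstein and Mayboroda \cite{DEM21} found one obstruction. If $d<n-2$ and $\beta=n-d-2$, then $D_\beta$ is itself a solution, and elliptic measure is comparable to $\sigma$ for every $\Gamma$. This value comes from an algebraic identity, and it was expected to be the only exception; see \cite{DEM21,DM23,Per22}. In other words, the conjecture was the following.
\begin{quote}
\emph{If $\beta\ne n-d-2$ and the elliptic measure of $L_\beta$ is $A_\infty(\sigma)$, then $d$ is an integer and $\Gamma$ is uniformly rectifiable.}
\end{quote}
In this article we show that the conjecture is false for every choice of the parameters. This includes co-dimension two, where there is no exceptional value of $\beta$.

\begin{thm}[Main result]\label{thm:main}
Let $0<d<n-1$ and $0<\beta\le\infty$. There is an unbounded $d$-Ahlfors regular set $\Gamma\subset\R^n$ such that the following holds, where $L_\beta$ is defined with $\sigma=\HD^d|_\Gamma$.
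\begin{enumerate}[(i)]
\item $\Gamma=E\times\R^{\lceil d\rceil-1}$ with $E$ totally disconnected. If $d$ is an integer, then $\Gamma$ is purely $d$-unrectifiable.
\item The elliptic measure of $L_\beta$ with pole at infinity is a constant multiple of $\sigma$.
\item For every $X\in\Omega$, the elliptic measure $\omega^X$ is absolutely continuous with respect to $\sigma$, and for $\sigma$-a.e.\ $y$,
\[
C^{-1}\frac{\delta(X)}{|X-y|^{d+1}}\le\frac{d\omega^X}{d\sigma}(y)\le C\frac{\delta(X)}{|X-y|^{d+1}},\qquad C=C(n,d,\beta).
\]
\end{enumerate}
\end{thm}

So the Poisson kernel of $\Gamma$ obeys the same two-sided bounds as that of a $d$-plane. In particular, elliptic measure is $A_\infty(\sigma)$ and satisfies every reverse H\"older inequality. Solutions vanishing on $\Gamma$ also satisfy the Hopf lemma and the Lipschitz bound that \cite{EJS25} proves for $C^{1,1}$ graphs; see Corollary \ref{cor:hopf}.

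One might hope to rescue the converse by choosing a better distance function, by allowing matrix coefficients, or by testing with several operators. Our second theorem rules out the first two options and limits the third. The notation in the following definition is explained at the end of the introduction.

\begin{defn}\label{def:can}
A \emph{canonical operator} assigns to each $d$-Ahlfors regular measure $\mu$ on $\R^n$ an operator $L_\mu=-\divv(A_\mu\nabla\,\cdot\,)$, with $A_\mu$ continuous and symmetric on $\R^n\setminus\Gamma_\mu$, in such a way that:
\begin{enumerate}[(a)]
\item $\Lambda^{-1}I\le\delta_\mu^{n-d-1}A_\mu\le\Lambda I$, where $\Lambda$ depends on $\mu$ only through its regularity constant;
\item if $c>0$ and $T$ is a similarity with orthogonal part $O$, then $A_{cT_\#\mu}\circ T$ is a constant multiple of $OA_\mu O^{t}$;
\item if $\mu_j\to\mu$, then $A_{\mu_j}\to A_\mu$ locally uniformly on $\R^n\setminus\Gamma_\mu$.
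\end{enumerate}
\end{defn}

\begin{thm}\label{thm:general}
Let $0<d<n-1$, and let $L^1,\dots,L^k$ be canonical operators, with $1\le k<n-d$. Then there is a single $d$-Ahlfors regular set $\Gamma$ for which the conclusions of Theorem \ref{thm:main} hold for all of $L^1_\sigma,\dots,L^k_\sigma$. The constant $C$ depends only on $n$, $d$ and the operators.
\end{thm}

The condition $d<n-1$ is sharp. For $d=n-1$ the operator \eqref{eq:L} is the Laplacian, and the results quoted above apply.

Two questions remain open. We do not know whether $n-d$ suitably chosen operators can characterize rectifiability together. We also do not address the question, raised in \cite{DM22} and studied in \cite{Per22}, of whether the identity $L_\beta D_\beta=0$ forces $\mu$ to be flat when $\beta\neq n-d-2$. On our sets the Green function is only known to be comparable to $D_\beta$. Finer information on its gradient does characterize uniform rectifiability \cite{FL23}, and Theorem \ref{thm:main} shows that elliptic measure does not carry this information.

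\subsection{Technical comparison to prior work}
Two earlier constructions produce good elliptic measure on Cantor sets. David and Mayboroda \cite{DM21} fix the four corners Cantor set in the plane and design a coefficient adapted to it. David, Jeznach and Julia \cite{DJJ23} fix the Laplacian in the plane and construct Cantor sets of small dimension on which harmonic measure is comparable to Hausdorff measure. We take from \cite{DJJ23} the idea of adjusting the set at every generation so that its pieces receive equal shares of the measure.

In \cite{DJJ23} the adjustment rests on estimates of how harmonic measure responds when a gap is changed. In our setting the operator moves with the set, and the response can vanish identically, as it does for $\beta=n-d-2$. We therefore use no information about the response beyond continuity. Rotating two sibling pieces by half a turn exchanges them, so at some intermediate angle they receive the same measure. To do this in all generations at once, we use the Borsuk--Ulam theorem for the automorphism group of the binary tree, which Gromov introduced to prove his waist inequality \cite{Gro03}; see also \cite{Mem11}. Higher co-dimension provides the room to rotate the pieces without collisions.

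A second difficulty is that $\HD^d|_\Gamma$ does not depend continuously on $\Gamma$, although it enters the definition of the operator. We first work with a measure that does depend continuously on the construction. We then select, from a compact family of solutions, one for which this measure is a multiple of Hausdorff measure. The use of compact families closed under magnification is in the spirit of Furstenberg's microsets \cite{Fur08}.

\subsection{Outline of the argument and the paper}
Section \ref{sec:ex} checks that the operators $L_\beta$ are canonical, so that Theorem \ref{thm:main} is a special case of Theorem \ref{thm:general}. Section \ref{sec:cantor} introduces a family of Cantor sets of dimension at most one, with one sphere of parameters for each branching. Section \ref{sec:measure} shows that elliptic measure depends continuously on the boundary. Section \ref{sec:lemmas} contains the Borsuk--Ulam theorem and the selection principle, neither of which involves a PDE. These ingredients are combined in Section \ref{sec:main}. Appendix \ref{sec:app} lists the results we quote from the elliptic theory.

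\subsection*{Notations and definition of weak solutions}
Balls $B_r(x)$ are open, $\Leb^m$ is Lebesgue measure on $\R^m$, and $\HD^d$ is defined by sums of $d$-th powers of diameters. We write $\mu\propto\mu'$ if two measures agree up to a positive constant factor. The support of a Radon measure $\mu$ is $\Gamma_\mu$, and $\del_{}$\,the distance to it is $\delta_\mu$.

A nonzero Radon measure $\mu$ is \emph{$d$-Ahlfors regular} with constant $C_0$, written $\mu\in\M^d(C_0)$, if
\[
C_0^{-1}r^d\le\mu(B_r(x))\le C_0r^d\qquad\text{for all }x\in\Gamma_\mu,\ r>0.
\]
In this case $\mu$ is comparable to $\HD^d|_{\Gamma_\mu}$, and we call $\Gamma_\mu$ a $d$-Ahlfors regular set. For $x\in\Gamma_\mu$, the rescaled measure $\mu_{x,r}(F)=r^{-d}\mu(x+r F)$ again belongs to $\M^d(C_0)$. The notation $\mu_j\to\mu$ between Ahlfors regular measures means weak convergence with a common constant $C_0$. It implies that $\delta_{\mu_j}\to\delta_\mu$ locally uniformly. The set of $\mu\in\M^d(C_0)$ with $0\in\Gamma_\mu$ is compact and metrizable for this convergence. A set is \emph{purely $d$-unrectifiable} if it meets every Lipschitz image of $\R^d$ in an $\HD^d$-null set.

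A \emph{solution} of $L=-\divv(A\nabla\,\cdot\,)$ in an open subset of $\Omega$ is a weak solution in $W^{1,2}_{\mathrm{loc}}$. A solution $u$ in $B\setminus\Gamma$ \emph{vanishes on $\Gamma\cap B$} if it extends continuously by zero there and $|\nabla u|^2\delta^{-n+d+1}$ is locally integrable in $B$.

\section{Examples of canonical operators}\label{sec:ex}

\subsection*{The operators $L_\beta$}
Let $\mu\in\M^d(C_0)$ and $\beta<\infty$. Split the integral in \eqref{eq:L} into dyadic annuli centered at $X$. This gives $D_\beta\simeq\delta$, which is (a) of Definition \ref{def:can}. It also shows that the region $|X-y|>R$ contributes $O(R^{-\beta})$, uniformly in $\mu$. Hence weak convergence of the measures gives locally uniform convergence of $D_\beta$ away from the limiting support, which is (c). If $T$ is a similarity with ratio $r$, then replacing $\mu$ by $cT_\#\mu$ and $X$ by $TX$ multiplies the integral by $cr^{-d-\beta}$, which gives (b). For $\beta=\infty$ the three properties are immediate.

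\subsection*{Other kernels and matrix coefficients}
The same computations apply to products of different regularized distances and to their derivatives. For example, $A_\mu=(D_\beta D_{\beta'})^{(-n+d+1)/2}I$ and
\[
A_\mu=D_\beta^{-n+d+1}\big(I+\delta^2\,\nabla\log D_{\beta'}\otimes\nabla\log D_{\beta'}\big),\qquad 0<\beta,\beta'<\infty,
\]
both define canonical operators.

\section{Cantor sets with rotating branches}\label{sec:cantor}

In this section we fix $0<s\le1$ and integers $k$ and $N$ with $1\le k<N-s$. We set $\lambda=2^{-1/s}\le 1/2$, and we let $\Sp^k\subset\R^N$ be the unit sphere of the span of $e_1,\dots,e_{k+1}$.

For $u\in\Sp^k$ we define an orthogonal map $R_u$ of $\R^N$. If $s<1$, then $R_u$ is the identity. If $s=1$, then $k\le N-2$, so $e_N$ is orthogonal to $\Sp^k$, and $R_u$ is the reflection exchanging $u$ and $e_N$:
\[
R_ux=x-\big((u-e_N)\cdot x\big)(u-e_N).
\]
The purpose of this reflection is to make consecutive splitting directions perpendicular. In both cases the similarity
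\[
f_u(x)=u+\lambda R_ux
\]
depends continuously on $u$ and maps $\overline{B_2(0)}$ into itself.

Let $W$ be the set of finite words in the letters $+$ and $-$, and let $|v|$ be the length of $v\in W$. A \emph{configuration} is a family $\uu=(u_v)_{v\in W}$ in the compact product space $(\Sp^k)^W$. It determines similarities $\Phi_v=\Phi_v^{\uu}$ by
\begin{equation}\label{eq:Phi}
\Phi_\varnothing=\mathrm{id},\qquad\Phi_{v\pm}=\Phi_v\circ f_{\pm u_v}.
\end{equation}
For an infinite word $\tau$, let $\pi_\uu(\tau)=\lim_j\Phi_{\tau_1\cdots\tau_j}(0)$. We write $K_v(\uu)$ for the image under $\pi_\uu$ of the infinite words beginning with $v$, and we set $K(\uu)=K_\varnothing(\uu)\subset\overline{B_2(0)}$. Finally, $\nu_\uu$ is the image under $\pi_\uu$ of the fair coin-tossing measure.

The limit defining $\pi_\uu(\tau)$ is uniform in $\uu$ and $\tau$. Thus $\nu_\uu$ depends weakly continuously on $\uu$, and each $K_v(\uu)$ depends continuously on $\uu$ in Hausdorff distance.

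\begin{lemma}[Uniform separation]\label{lem:sep}
There is $\gamma=\gamma(s)>0$ such that, for every configuration and every $v\in W$,
\begin{equation}\label{eq:sep}
\diam K_v\le4\lambda^{|v|},\qquad\dist(K_{v+},K_{v-})\ge2\gamma\lambda^{|v|}.
\end{equation}
Consequently $\nu_\uu(B_r(x))\simeq r^s$ for $x\in K$ and $0<r\le1$, with constants independent of $\uu$. Moreover, all points $x_0,\dots,x_p\in K$ satisfy
\begin{equation}\label{eq:chain}
\max_{0\le i<p}|x_{i+1}-x_i|\ge\frac\gamma2\,|x_p-x_0|.
\end{equation}
\end{lemma}

\begin{proof}
The diameter bound holds because $K_v\subset\Phi_v(\overline{B_2(0)})$. For the separation, note that a point of $\Phi_v^{-1}(K_{v\pm})$ has the form
\[
x=u+\lambda R_uu'+\sum_{j\ge2}\lambda^j\xi_j,
\]
where $u=\pm u_v$, $u'\in\Sp^k$, and the $\xi_j$ are unit vectors. If $s<1$, then $x\cdot u\ge1-\lambda/(1-\lambda)>0$. If $s=1$, then $R_uu'\cdot u=u'\cdot e_N=0$, so $x\cdot u\ge1-\sum_{j\ge2}2^{-j}=1/2$. In either case there is $\gamma>0$ with $\pm x\cdot u_v\ge\gamma$ on $\Phi_v^{-1}(K_{v\pm})$. This proves \eqref{eq:sep}.

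It follows that $\nu_\uu(K_v)=2^{-|v|}=\lambda^{s|v|}$, and that each child $K_{v\pm}$ is at distance at least $2\gamma\lambda^{|v|}$ from the rest of $K$. The estimate on $\nu_\uu(B_r(x))$ is immediate from this and the diameter bound.

For \eqref{eq:chain}, suppose $x_0\ne x_p$, and let $K_v$ be the smallest piece containing both points. Then $|x_p-x_0|\le4\lambda^{|v|}$. At some step the chain leaves the child of $K_v$ that contains $x_0$, and that step has length at least $2\gamma\lambda^{|v|}$.
\end{proof}

Different configurations can describe the same set with different labels. Let $W_\ell$ be the set of words of length less than $\ell$, and let $\mathcal G_\ell$ be the automorphism group of the rooted tree of words of length at most $\ell$. Each $g\in\mathcal G_\ell$ is described by signs $\epsilon_g(v)$, $v\in W_\ell$, through
\[
g(v\tau)=g(v)\,(\epsilon_g(v)\tau),\qquad\tau\in\{+,-\}.
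\]
Every choice of signs occurs exactly once, so $|\mathcal G_\ell|=2^{|W_\ell|}$. The group acts on families of vectors $a=(a_v)_{v\in W_\ell}$ by
\begin{equation}\label{eq:action}
(ga)_{g(v)}=\epsilon_g(v)\,a_v.
\end{equation}
We regard each $\uu\in(\Sp^k)^{W_\ell}$ as a configuration by setting $u_v=e_1$ for $|v|\ge\ell$.

\begin{lemma}[Relabeling]\label{lem:relabel}
If $\uu\in(\Sp^k)^{W_\ell}$ and $g\in\mathcal G_\ell$, then $\nu_{g\uu}=\nu_\uu$, and $K_{g(v)}(g\uu)=K_v(\uu)$ for $|v|\le\ell$.
\end{lemma}

\begin{proof}
We claim that $\Phi^{g\uu}_{g(v)}=\Phi^{\uu}_v$ for $|v|\le\ell$. This holds for the empty word. If it holds for some $v\in W_\ell$, then \eqref{eq:Phi} and \eqref{eq:action} give
\[
\Phi^{g\uu}_{g(v\tau)}=\Phi^{g\uu}_{g(v)}\circ f_{\epsilon_g(v)\tau\,(g\uu)_{g(v)}}=\Phi_v^{\uu}\circ f_{\tau u_v}=\Phi^{\uu}_{v\tau},
\]
which proves the claim by induction.

Let $K_*$ and $\nu_*$ be the set and the measure of the constant configuration $e_1$. Then $K_v=\Phi_v(K_*)$ for $|v|=\ell$, and $\nu_\uu=2^{-\ell}\sum_{|v|=\ell}(\Phi_v)_\#\nu_*$. Both assertions follow, since $g$ permutes the words of length $\ell$ and respects the tree structure.
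\end{proof}

\section{Elliptic measure under variations of the boundary}\label{sec:measure}

Throughout this section $L$ is a canonical operator, and the labels (E1)--(E5) refer to Appendix \ref{sec:app}. For each $\mu$, (E5) provides a positive solution $G_\mu$ of $L_\mu$ vanishing on $\Gamma_\mu$. It also provides the \emph{elliptic measure with pole at infinity} $\omega_\mu$, defined by
\begin{equation}\label{eq:riesz}
\int\phi\,d\omega_\mu=-\int A_\mu\nabla G_\mu\cdot\nabla\phi\,dX,\qquad\phi\in C_c^\infty(\R^n).
\end{equation}
The next proposition contains all that the construction uses about $\omega_\mu$. Compactness statements of this kind appear in \cite{DEM21,DM22}; we include the proof.

\begin{prop}[Continuity and covariance]\label{prop:cont}
The function $G_\mu$, and hence $\omega_\mu$, is unique up to a positive constant factor. Moreover:
\begin{enumerate}[(a)]
\item the support of $\omega_\mu$ is $\Gamma_\mu$;
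\item $\omega_{cT_\#\mu}\propto T_\#\omega_\mu$ for every $c>0$ and every similarity $T$;
\item if $\mu_j\to\mu$, then $c_j\omega_{\mu_j}\to\omega_\mu$ weakly for some constants $c_j>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $G$ and $G'$ be positive solutions in $\Omega$ vanishing on $\Gamma$. Applying (E3) on arbitrarily large balls gives $\sup G'/G\le C\inf G'/G$. In particular $t=\inf G'/G$ is positive. If $G'-tG$ were not identically zero, it would be positive by Harnack's inequality. The same argument would then give $\inf(G'-tG)/G>0$, contradicting the definition of $t$. This proves uniqueness.

Part (a) follows from (E5). Part (b) follows from uniqueness, Definition \ref{def:can}(b), and a change of variables in \eqref{eq:riesz}.

For (c), use the index $j$ for objects attached to $\mu_j$, and no index for those attached to $\mu$. Fix $X_0\in\Omega$ and normalize so that $G_j(X_0)=G(X_0)=1$ for large $j$. Extend $G_j$ by zero to $\Gamma_j$. By (E1) and (E2), on each ball $B$ the $G_j$ are bounded in $C^\alpha$, and
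\begin{equation}\label{eq:energy}
\int_B|\nabla G_j|^2\delta_j^{-n+d+1}\,dX\le C_B.
\end{equation}
Any subsequence therefore has a further subsequence that converges locally uniformly in $\R^n$ and weakly in $W^{1,2}_{\mathrm{loc}}(\Omega)$. The limit is nonnegative and equals $1$ at $X_0$. It solves $L_\mu$, because $A_j\to A$ locally uniformly in $\Omega$. It is zero on $\Gamma$, since every point of $\Gamma$ is a limit of points of $\Gamma_j$, and it inherits the bound \eqref{eq:energy}. By uniqueness the limit is $G$, so the whole sequence converges to $G$.

It remains to pass to the limit in \eqref{eq:riesz}. Ahlfors regularity gives $|B\cap\{\delta_j<t\}|\le C_Bt^{n-d}$ for $t\le 1$. Summing over dyadic values of $t$, the integral of $\delta_j^{-n+d+1}$ over $B\cap\{\delta_j<2\varepsilon\}$ is at most $C_B\varepsilon$. By \eqref{eq:energy} and Cauchy--Schwarz, for large $j$,
\[
\int_{B\cap\{\delta<\varepsilon\}}|A_j\nabla G_j|\,dX\le C_B\,\varepsilon^{1/2},
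\]
and the same bound holds for $A\nabla G$. On $B\cap\{\delta\ge\varepsilon\}$ we have $A_j\nabla G_j\to A\nabla G$ weakly in $L^2$. Hence $\int\phi\,d\omega_j\to\int\phi\,d\omega$ for all $\phi\in C_c^\infty(\R^n)$. Since the measures are positive, this proves (c).
\end{proof}

The next lemma reduces part (iii) of the main theorem to part (ii).

\begin{lemma}[Poisson kernel bounds]\label{lem:poisson}
Suppose that $\mu\in\M^d(C_0)$ and $\omega_\mu=\mu$. Then $G_\mu\simeq\delta$ in $\Omega$. For every $X\in\Omega$ we have $\omega^X\ll\mu$ and
\[
\frac{d\omega^X}{d\mu}(y)\simeq\frac{\delta(X)}{|X-y|^{d+1}}\qquad\text{for $\mu$-a.e.\ }y.
\]
The constants depend only on $n$, $d$, $C_0$ and $\Lambda$.
\end{lemma}

\begin{proof}
Fix $X\in\Omega$, and let $x\in\Gamma$ be a nearest point. By (E1) and (E5),
\[
G_\mu(X)\simeq G_\mu(Y_{x,\delta(X)})\simeq\delta(X)^{1-d}\mu(B_{\delta(X)}(x))\simeq\delta(X).
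\]

Now let $y\in\Gamma$, $R=|X-y|$ and $0<r<R/4$, and set $h(Z)=\omega^Z(B_r(y))$. By (E5), $h(Y_{y,R})\simeq(r/R)^d$. By (E1), the same estimate holds at every $Z\in B_{3R}(y)$ with $\delta(Z)\gtrsim R$. We claim that
\begin{equation}\label{eq:h}
h(X)\simeq\frac{\delta(X)}{R}\Big(\frac rR\Big)^d.
\end{equation}
Let $M\ge2$ be the constant in (E3). If $\delta(X)\ge R/(4M)$, then \eqref{eq:h} is the estimate just obtained.

Otherwise $|x-y|\ge7R/8$, so $B_{R/2}(x)$ is disjoint from $B_r(y)$. By (E4), $h$ vanishes on $\Gamma\cap B_{R/2}(x)$. With $\rho=R/(2M)$ we have $X\in B_\rho(x)$, and (E3) gives
\[
\frac{h(X)}{G_\mu(X)}\simeq\frac{h(Y_{x,\rho})}{G_\mu(Y_{x,\rho})}\simeq\frac1R\Big(\frac rR\Big)^d.
\]
This proves \eqref{eq:h}. Thus $\omega^X(B_r(y))/\mu(B_r(y))\simeq\delta(X)|X-y|^{-d-1}$ for every $y\in\Gamma$ and all small $r$. The lemma follows from the differentiation theorem for Radon measures.
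\end{proof}

\section{Equipartition and Hausdorff measure}\label{sec:lemmas}

The first lemma is due to Gromov \cite{Gro03}; see also \cite{Mem11}. We recall its short proof.

\begin{lemma}[Borsuk--Ulam on the binary tree]\label{lem:BU}
Let $F:(\Sp^k)^{W_\ell}\to(\R^k)^{W_\ell}$ be continuous, and suppose that $F(g\uu)=gF(\uu)$ for all $g\in\mathcal G_\ell$, where both actions are given by \eqref{eq:action}. Then $F$ has a zero.
\end{lemma}

\begin{proof}
Write $P=(\Sp^k)^{W_\ell}$ and $V=(\R^k)^{W_\ell}$. The action on $P$ is free. Indeed, if $g\uu=\uu$ and $g(v)=v$, then $\epsilon_g(v)u_v=u_v$. Hence $\epsilon_g(v)=+$ and $g$ fixes both children of $v$, so $g$ is the identity by induction from the root.

Therefore $P/\mathcal G_\ell$ is a closed manifold, and $(P\times V)/\mathcal G_\ell$ is a vector bundle over it whose rank equals the dimension of the base. Equivariant maps $P\to V$ are the sections of this bundle.

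Consider the equivariant map $F_0(\uu)_v=p(u_v)$, where $p:\R^{k+1}\to\R^k$ drops the last coordinate. Its zeros are the points with $u_v=\pm e_{k+1}$ for all $v$. They are nondegenerate, and there are $2^{|W_\ell|}=|\mathcal G_\ell|$ of them, so they form a single orbit. The section defined by $F_0$ is thus transverse to the zero section and has exactly one zero.

The parity of the number of zeros is the same for all transverse sections. If $F$ had no zero, a smooth approximation of the corresponding section would be a transverse section with no zeros, which is impossible.
\end{proof}

The second lemma lets us replace an arbitrary Ahlfors regular measure by Hausdorff measure.

\begin{lemma}[Selecting Hausdorff measure]\label{lem:select}
Let $\mathcal F\subset\M^d(C_0)$ be nonempty and compact. Suppose that $\mu_{x,r}\in\mathcal F$ whenever $\mu\in\mathcal F$, $x\in\Gamma_\mu$ and $r>0$. Then there is $\mu\in\mathcal F$ with $\mu=\Theta\,\HD^d|_{\Gamma_\mu}$ for a constant $\Theta\in[2^{-d}C_0^{-1},C_0]$.
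\end{lemma}

\begin{proof}
For $\mu\in\mathcal F$, define the maximal density
\[
\Theta(\mu)=\sup\Big\{\frac{\mu(U)}{(\diam U)^d}\ :\ U\text{ bounded, open and nonempty}\Big\}.
\]
Ahlfors regularity gives $2^{-d}C_0^{-1}\le\Theta(\mu)\le C_0$. For open $U$, the function $\mu\mapsto\mu(U)$ is lower semicontinuous. Hence $\Theta(\cdot)$ is lower semicontinuous and attains its minimum on $\mathcal F$. Let $\mu$ be a minimizer, and write $\Theta=\Theta(\mu)$ and $\Gamma=\Gamma_\mu$. Since Hausdorff measure can be computed with open coverings, $\mu\le\Theta\,\HD^d|_\Gamma$.

For the reverse inequality, fix $0<\theta<\Theta$. By minimality, the open sets
\[
\{\mu'\in\mathcal F:\mu'(U)>\theta(\diam U)^d\},\qquad U\text{ bounded, open and nonempty},
\]
cover $\mathcal F$. Finitely many of them suffice, say those given by $U_1,\dots,U_p\subset B_R(0)$. Apply this to the measures $\mu_{x,r/R}$ and use inner regularity. We find $c>0$ such that every ball $B_r(x)$ with $x\in\Gamma$ contains a compact set $F$ with
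\begin{equation}\label{eq:dense}
\mu(F)\ge\theta(\diam F)^d\qquad\text{and}\qquad\mu(F)\ge c\,\mu(B_r(x)).
\end{equation}

Let $O$ be a bounded open set, and let $\varepsilon>0$. By Vitali's covering lemma, $O$ contains finitely many disjoint balls centered on $\Gamma$, of radius less than $\varepsilon$, that carry a fixed fraction of $\mu(O)$. Remove from each of them a compact set as in \eqref{eq:dense}. What remains of $O$ is open and has measure at most $(1-c')\mu(O)$, where $c'>0$ does not depend on $O$ or $\varepsilon$.

Repeating this on the remaining open set, we obtain disjoint compact sets $F_i\subset O$ of diameter at most $2\varepsilon$ that cover $\mu$-almost all of $O$ and satisfy
\[
\sum_i(\diam F_i)^d\le\theta^{-1}\mu(O).
\]
The uncovered part of $\Gamma\cap O$ is $\mu$-null, and hence $\HD^d$-null by Ahlfors regularity. Letting $\varepsilon\to0$ and then $\theta\to\Theta$ gives $\Theta\,\HD^d(\Gamma\cap O)\le\mu(O)$. Outer regularity extends this to all Borel sets.
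\end{proof}

\section{The main balancing argument}\label{sec:main}

We now prove Theorem \ref{thm:general}, which contains Theorem \ref{thm:main} by Section \ref{sec:ex}.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Set
\[
m=\lceil d\rceil-1,\qquad s=d-m\in(0,1],\qquad N=n-m.
\]
Then $1\le k<n-d=N-s$, so the construction of Section \ref{sec:cantor} is available in $\R^N$. We write $\omega^i_\mu$ for the elliptic measure of $L^i_\mu$ with pole at infinity.

\medskip
\textbf{Step one: reduction to dimension $s$.}
Let $\nu$ be an $s$-Ahlfors regular measure on $\R^N$. Then $\mu=\nu\times\Leb^m$ is $d$-Ahlfors regular on $\R^n$, with constant controlled by that of $\nu$.

Let $T$ be the reflection in a hyperplane orthogonal to one of the last $m$ coordinate axes. It preserves $\mu$, so $T_\#\omega^i_\mu=c\,\omega^i_\mu$ by Proposition \ref{prop:cont}(b). Since $T$ is an involution, $c=1$. These reflections generate all translations of the factor $\R^m$, and therefore
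\[
\omega^i_{\nu\times\Leb^m}=\varpi^i_\nu\times\Leb^m
\]
for a Radon measure $\varpi^i_\nu$ on $\R^N$, defined up to a positive factor. The maps $\nu\mapsto\varpi^i_\nu$ inherit properties (a), (b) and (c) of Proposition \ref{prop:cont}.

We call $\nu$ \emph{balanced} if $\varpi^i_\nu\propto\nu$ for $1\le i\le k$. We shall use the following observation twice.
\begin{equation}\label{eq:closed}
\parbox{0.84\textwidth}{Suppose that $\nu_j\to\nu$ and $R_j\to\infty$. If each $\varpi^i_{\nu_j}$ is a constant multiple of $\nu_j$ on $B_{R_j}(0)$, then $\nu$ is balanced.}
\end{equation}
Indeed, by (c) there are constants $c_j>0$ with $c_j\nu_j\to\varpi^i_\nu$ weakly. Both $\nu$ and $\varpi^i_\nu$ are nonzero, so $c_j$ converges to some $c\in(0,\infty)$, and $\varpi^i_\nu=c\nu$.

\medskip
\textbf{Step two: balancing a compact Cantor set.}
The elliptic theory requires an unbounded boundary, so we add a fixed piece. Let $\eta$ be an $s$-Ahlfors regular measure supported on the line $3e_2+\R e_1$. We may take length if $s=1$, and the natural measure on an unbounded self-similar Cantor set of ratio $\lambda$ if $s<1$. Its support is at distance at least $1$ from every $K(\uu)$.

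By Lemma \ref{lem:sep}, the measures $\tilde\nu_\uu=\nu_\uu+\eta$ all belong to $\M^s(C_1)$ for some $C_1=C_1(s,N)$, and they depend continuously on $\uu$. For $v\in W$, define $F_v(\uu)\in\R^k$ by
\[
F_v(\uu)=\left(\frac{\varpi^i_{\tilde\nu_\uu}(K_{v+}(\uu))-\varpi^i_{\tilde\nu_\uu}(K_{v-}(\uu))}{\varpi^i_{\tilde\nu_\uu}(K(\uu))}\right)_{i=1}^k.
\]
The denominators are positive by (a), and the quotients do not depend on the normalization of the measures.

Each $F_v$ is continuous on $(\Sp^k)^W$. To see this, fix $\uu$ and a word $w$. By \eqref{eq:sep}, there is $\phi\in C_c(\R^N)$ that equals $1$ near $K_w(\uu)$ and vanishes near the rest of the support of $\tilde\nu_\uu$. For $\uu'$ close to $\uu$ we then have
\[
\varpi^i_{\tilde\nu_{\uu'}}(K_w(\uu'))=\int\phi\,d\varpi^i_{\tilde\nu_{\uu'}},
\]
and continuity follows from (c).

Now restrict to $\uu\in(\Sp^k)^{W_\ell}$, and let $g\in\mathcal G_\ell$ and $v\in W_\ell$. By Lemma \ref{lem:relabel}, $\tilde\nu_{g\uu}=\tilde\nu_\uu$, so these two configurations have the same elliptic measures. By the same lemma, the children of $K_{g(v)}(g\uu)$ are those of $K_v(\uu)$, in the same order if $\epsilon_g(v)=+$ and in the opposite order otherwise. Hence
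\[
F_{g(v)}(g\uu)=\epsilon_g(v)F_v(\uu),
\]
which says that the map $(F_v)_{v\in W_\ell}$ is equivariant. Lemma \ref{lem:BU} gives a configuration at which $F_v=0$ for all $v\in W_\ell$.

The sets $\{\uu\in(\Sp^k)^W:F_v(\uu)=0\text{ for all }v\in W_\ell\}$ are therefore nonempty, compact, and decreasing in $\ell$. Choose $\uu$ in their intersection. For this configuration each $\varpi^i_{\tilde\nu_\uu}$ gives $K_v$ the fraction $2^{-|v|}$ of the mass of $K$. Hence
\begin{equation}\label{eq:balanced}
\varpi^i_{\tilde\nu_\uu}\big|_{K(\uu)}\propto\nu_\uu,\qquad1\le i\le k.
\end{equation}

\medskip
\textbf{Step three: a compact family of balanced measures.}
Let $\mathcal E$ be the set of balanced measures $\nu\in\M^s(C_1)$ with $0\in\Gamma_\nu$ such that \eqref{eq:chain} holds for all $x_0,\dots,x_p\in\Gamma_\nu$. Every such support is totally disconnected, because two points of a connected set can be joined within the set by chains with arbitrarily short steps.

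The inequality \eqref{eq:chain} is invariant under similarities and passes to limits of supports. Together with (b) and \eqref{eq:closed}, this shows that $\mathcal E$ is compact and invariant under the rescalings $\nu\mapsto\nu_{x,r}$ with $x\in\Gamma_\nu$.

The family $\mathcal E$ is also nonempty. Take $\uu$ from Step two and a point $x\in K(\uu)$. Choose $r_j\to0$ so that the measures $\nu_j=(\tilde\nu_\uu)_{x,r_j}$ converge to some $\nu$. Inside $B_{1/r_j}(0)$ the support of $\nu_j$ is part of a rescaled copy of $K(\uu)$. By \eqref{eq:balanced} and (b), each $\varpi^i_{\nu_j}$ is a multiple of $\nu_j$ in that ball. So $\nu$ is balanced by \eqref{eq:closed}, and its support satisfies \eqref{eq:chain} by Lemma \ref{lem:sep}. Thus $\nu\in\mathcal E$.

\medskip
\textbf{Step four: conclusion.}
The family $\mathcal F=\{\nu\times\Leb^m:\nu\in\mathcal E\}$ satisfies the hypotheses of Lemma \ref{lem:select}, with $C_0=C_0(n,d)$. So there is $\mu=\nu\times\Leb^m\in\mathcal F$ with $\mu=\Theta\sigma$, where
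\[
\Gamma=\Gamma_\nu\times\R^m,\qquad\sigma=\HD^d|_\Gamma.
\]
The bounds on $\Theta$ show that the regularity constant of $\sigma$ depends only on $n$ and $d$. By Proposition \ref{prop:cont}(b), applied with $T$ the identity,
\[
\omega^i_\sigma\propto\omega^i_\mu=\varpi^i_\nu\times\Leb^m\propto\sigma,\qquad1\le i\le k.
\]
This is (ii), and (iii) follows from Lemma \ref{lem:poisson}.

The first statement in (i) holds with $E=\Gamma_\nu$. Suppose finally that $d$ is an integer, so that $m=d-1$, and that $\Gamma$ has a $d$-rectifiable subset of positive measure. At almost every point $x$ of that subset, the rest of $\Gamma$ has density zero, and the measures $\sigma_{x,r}$ converge as $r\to0$ to a multiple of $\HD^d$ on a $d$-plane (see \cite{Mat95}). Since $\mathcal F$ is compact and invariant under rescaling, that plane is the support of an element of $\mathcal F$. It therefore has the form $E'\times\R^{d-1}$ with $E'$ totally disconnected. But the projection of a plane is connected, so $E'$ is a point and the plane has dimension $d-1$. This contradiction completes the proof.
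\end{proof}

\begin{rmk}
The proof of (i) and (ii) uses the operators only through properties (a), (b) and (c) of Proposition \ref{prop:cont}. It therefore applies to any rule $\mu\mapsto\omega_\mu$ with these three properties, whether or not it comes from a linear equation.
\end{rmk}

We end with the boundary behavior of solutions.

\begin{cor}[Linear vanishing on an unrectifiable set]\label{cor:hopf}
Let $\Gamma$ and $L_\beta$ be as in Theorem \ref{thm:main}, and let $x\in\Gamma$. Suppose that $u\in C(\overline{B_r(x)})$ solves $L_\beta u=0$ in $B_r(x)\setminus\Gamma$ and vanishes on $\Gamma\cap B_r(x)$, with $u=0$ on $\Gamma\cap\partial B_r(x)$. Then
\[
|u|+\delta|\nabla u|\le C\,\frac\delta r\sup_{B_r(x)}|u|\qquad\text{in }B_{r/8}(x)\setminus\Gamma.
\]
If in addition $u>0$ in $B_r(x)\setminus\Gamma$, then $u\simeq(\delta/r)\,u(Y_{x,r/M})$ in $B_{r/M}(x)\setminus\Gamma$, with $M$ and $Y_{x,r/M}$ as in Appendix \ref{sec:app}.
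\end{cor}

\begin{proof}
The second assertion is (E3) applied to $u$ and $G_\sigma\simeq\delta$.

For the first, let $h(X)=\omega^X(\Gamma\setminus B_{r/2}(x))$. Integrating the upper bound in Theorem \ref{thm:main}(iii) gives $h\le C\delta/r$ in $B_{r/4}(x)$. The lower bound gives $h(X)\ge c$ for $X\in\partial B_r(x)\setminus\Gamma$. Indeed, if $\delta(X)\le r/8$, we integrate over the ball of radius $\delta(X)$ about a nearest point of $\Gamma$. Otherwise we integrate over $B_{Cr}(x)\setminus B_{r/2}(x)$.

The maximum principle now gives $|u|\le c^{-1}h\sup|u|$ in $B_r(x)\setminus\Gamma$, and hence the bound on $|u|$. Since $|\nabla\log D_\beta|\le C/\delta$, the gradient bound follows from interior estimates in the balls $B_{\delta(X)/2}(X)$.
\end{proof}

\appendix
\section{Elliptic theory for boundaries of high co-dimension}\label{sec:app}

Let $0<d<n-1$, $\mu\in\M^d(C_0)$, $\Gamma=\Gamma_\mu$ and $\Omega=\R^n\setminus\Gamma$. Let $L=-\divv(A\nabla\,\cdot\,)$ with $A$ symmetric and $\Lambda^{-1}I\le\delta^{n-d-1}A\le\Lambda I$. Statements (E1)--(E4) are proved in \cite{DFM21}; see Chapters 2, 8, 9 and 11 there. The constants $C$, $M\ge2$ and $\alpha>0$, as well as all implicit constants, depend only on $n$, $d$, $C_0$ and $\Lambda$. Throughout, $x\in\Gamma$ and $r>0$.

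\begin{enumerate}[label=(E\arabic*),leftmargin=*]
\item \emph{Corkscrew points and Harnack chains.} The set $\Omega$ is connected, and there is a point $Y_{x,r}\in B_r(x)$ with $\delta(Y_{x,r})\ge r/C$. Nonnegative solutions satisfy the interior Harnack inequality. If $u\ge0$ is a solution in $\Omega$ and $|X-Y|\le t\min\{\delta(X),\delta(Y)\}$, then $u(X)\le C(t)u(Y)$.

\item \emph{Boundary estimates.} If $u\ge0$ is a solution in $B_{Mr}(x)\setminus\Gamma$ vanishing on $\Gamma\cap B_{Mr}(x)$, then
\[
\sup_{B_r(x)}u+r^\alpha[u]_{C^\alpha(B_r(x))}+\Big(r^{1-d}\int_{B_r(x)}|\nabla u|^2\delta^{-n+d+1}\Big)^{1/2}\le Cu(Y_{x,r}).
\]

\item \emph{Comparison principle.} If $u$ and $v$ are positive solutions as in (E2), then $u/v\simeq u(Y_{x,r})/v(Y_{x,r})$ in $B_r(x)\setminus\Gamma$.

\item \emph{Elliptic measure.} There are probability measures $\omega^X$ on $\Gamma$, $X\in\Omega$, that represent the solution of the Dirichlet problem with continuous, compactly supported data. For a Borel set $F\subset\Gamma$, the function $X\mapsto\omega^X(F)$ is a solution in $\Omega$. It vanishes on $\Gamma\cap B$ for every ball $B$ disjoint from $F$.

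\item \emph{Pole at infinity.} There are a positive solution $G$ in $\Omega$ vanishing on $\Gamma$ and a Radon measure $\omega^\infty$ on $\Gamma$, related by \eqref{eq:riesz}, such that for $0<r\le R$,
\[
\omega^\infty(B_r(x))\simeq r^{d-1}G(Y_{x,r}),\qquad
\omega^{Y_{x,R}}(B_r(x))\simeq\frac{\omega^\infty(B_r(x))}{\omega^\infty(B_R(x))}.
\]
\end{enumerate}

The objects in (E5) are constructed in \cite[Section 6]{DEM21}; see also \cite{DM22}. If $g$ is the Green function of $L$ and $X_0\in\Omega$ is fixed, they are limits of $g(X,\cdot)/g(X,X_0)$ and $\omega^X/g(X,X_0)$ as $X\to\infty$. The two estimates in (E5) are the limits of
\[
\omega^X(B_r(x))\simeq r^{d-1}g(X,Y_{x,r}),\qquad
\omega^{Y_{x,R}}(B_r(x))\simeq\frac{\omega^X(B_r(x))}{\omega^X(B_R(x))},
\]
which hold for $X\in\Omega\setminus B_{2R}(x)$ by \cite[Chapter 11]{DFM21}.

\end{document}
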